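\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{True Self-Avoiding Walk in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The true self-avoiding walk on $\Z^d$ steps to a neighbor with probability proportional to $e^{-\beta k}$, where $k$ is the number of its earlier visits to that neighbor. We show that if $d\ge3$ and $\beta$ is small, then this walk is transient and its scaling limit is Brownian motion.
\end{abstract}
\maketitle

\section{True Self-Avoiding Walk}

A random walk on $\Z^d$, started at the origin, is \emph{self-repelling} if it steps from $x$ to a neighbor $y$ with probability proportional to $w(k)$, where $k$ is the number of visits it has made to $y$ (site repulsion) or the number of times it has crossed the edge $xy$ (bond repulsion). Here $w$ is positive and nonincreasing, with $w(0)=1$. The case $w(k)=e^{-\beta k}$ is the true self-avoiding walk of Amit, Parisi and Peliti \cite{APP}, who predicted in 1983 that it is diffusive for $d\ge3$. Call the repulsion \emph{$\eps$-weak} if $w(k)\ge1-\eps$ for $k\le1/\eps$. We prove the prediction for weak repulsion: in every dimension $d\ge3$, if $\eps$ is small then the walk is transient and converges to Brownian motion (Theorem~\ref{thm:main}).

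In one dimension the model is well understood through the work of T\'oth \cite{T} and T\'oth and Werner \cite{TW}. For $d\ge3$, Horv\'ath, T\'oth and Vet\H o \cite{HTV} proved diffusive bounds, and for special jump rates a central limit theorem, for a continuous-time variant started from a stationary random profile of local times. Their method needs an explicit invariant measure. For the walk defined above we know of no published proof of transience in any dimension. Benjamini and Wilson \cite{BW} proved that excited random walk is transient by a monotone coupling with simple random walk, but no such coupling is available when the direction of the push depends on the past. The closest earlier work is that of Elboim and Kozma \cite{EK}, who built on \cite{ES} to treat weakly once-reinforced walk for $d\ge6$. They use the fact that in high dimensions the walk often avoids its entire past.

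In $\Z^3$, two stretches of the path of length $n$ meet about $\sqrt n$ times, and the resulting pushes could move the walk as far as diffusion does. We show that a single push is not amplified by the later intersections that it alters, and then that the pushes cancel by symmetry. A Harnack inequality keeps dense regions from spreading, and the Dirichlet energy of the local time keeps the walk from being trapped in them.

From \cite{EK} we borrow the adversary who controls the walk outside a ball, and the supermartingale that makes disjoint balls effectively independent. The induction on scales is in the tradition of \cite{BK,SZ}. Our telescoping sums are versions of Lindeberg's method and of path coupling \cite{BD}, and an energy of the local time also underlies the invariant measure in \cite{HTV}.

\section{Good Environments}

Fix $d\ge3$. A jump from $x$ to $y$ uses the \emph{cell} $c(x,y)$, which is the vertex $y$ for site repulsion and the edge $xy$ for bond repulsion. An \emph{environment} assigns a nonnegative integer to each cell. Step $t$ of a path goes from $X_{t-1}$ to $X_t$, and $X[I]$ is the environment that counts the cells used by the steps in $I$.

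We make the walk lazy. The \emph{walk from $(A,x)$} starts at $x$, and its \emph{state} at time $t$ is $(A_t,X_t)$, where $A_t=A+X[1,t]$. With probability $1/2$ it stays put and uses no cell. Otherwise it jumps to $y$ with probability proportional to $w(A_t(c(X_t,y)))$. It is \emph{fresh} if $A=0$. We write $B(x,r)$ for a Euclidean ball and $\Sigma^r$ for the $r$-neighborhood of a set $\Sigma$.

If two sequences of points indexed by $0,\dots,m$ disagree at $S$ times, let their distance be
\[ d_m=(S/m)^{3/4}. \]
Let $D_m(A,x;A',x')$ be the minimum of $\E d_m$ over couplings of the walks from $(A,x)$ and $(A',x')$. By Kantorovich duality it is also the maximum of $\E\Psi(X)-\E\Psi(X')$ over $1$-Lipschitz functions $\Psi$ on the set of all sequences. The effect of one push is measured by
\[ \nabla_m(A,x)=\max\bigl\{D_m(A,x;A',x'):\ |x'-x|=1,\ A'=A\text{ or }A+\delta_{c(x,x')}\bigr\}. \]

\begin{lemma}\label{lem:kick}
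Let $X$ be the walk from $(A,x)$. Let $H_t$ be an environment $H_0$ plus the steps of $X$ up to time $t$, except that some steps are omitted, by a decision made before the step. Call $t$ a \emph{kick} if step $t+1$ is omitted or if $H_t\ne A_t$ on some cell $c(X_t,\cdot)$. Suppose that $\nabla_m(H_t,X_t)\le s$ for all $t<m$, outside an event of probability $q$. Then
\[ D_m(A,x;H_0,x)\le 2s\,\E[\#\text{ kicks before time }m]+2q. \]
\end{lemma}
\begin{proof}
Let $v_t$ be the expected value of $\Psi$ when $X_0,\dots,X_t$ is continued by the walk from $(H_t,X_t)$. Then $v_m=\Psi(X)$. The increment $v_{t+1}-v_t$ has conditional mean zero unless $t$ is a kick, and by the triangle inequality its size is at most $2\nabla_m(H_t,X_t)$. Sum up to the first time that $\nabla_m>s$.
\end{proof}

We use the inequalities of Azuma and Freedman and the martingale invariance principle. We also use Khasminskii's bound: if the jumps of an increasing adapted process are at most $u$, and so is its conditional expected further increase at every time, then its total increase exceeds $3ku$ with probability at most $2^{-k}$.

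Put $\theta=1/(1000d)$, $\gamma=\theta/2$ and $a=\gamma/100$. We will choose a small $\eta>0$ and then large integers $M$, $g$, $\kappa$, in this order. Let
\[ \la_n=(\log n)^2,\qquad \ell_n=\la_n^{30}\sqrt n,\qquad R_{n,i}=100^{g+1-i}\ell_n . \]
Rounding to integers is ignored.

Lemma~\ref{lem:kick} adds to one environment a path that was generated in another, so our induction hypothesis has to allow this. Let $P(n)$ be the statement that one can define when an environment is \emph{$(n,i)$-good at $x$}, for $0\le i\le g$, so that the following hold.

\smallskip
(P1) The property depends only on the environment in $B(x,2R_{n,0})$ and weakens as $i$ grows. It implies that $A(c(x,\cdot))\le n^4$. The zero environment is $(n,0)$-good everywhere.

\smallskip
(P2) Let a \emph{target} $A$ and a \emph{source} $A'$ be $(n,i)$-good at $x$, with $i<g$. Let $X$ start anywhere and follow the rule of the walk in the environment $A'+X[1,t]$ while it is in $B(x,2R_{n,0})$. Elsewhere its steps are chosen by an adversary who knows the past. Then the following holds with probability at least $1-n^{-\kappa}$. If by time $t$ the process has spent time at most $\la_n^5\ell_n^2$ in some ball $B(z,\ell_n)$ with $|z-x|\le20\ell_n$, and $I\subset[1,t]$ is a union of at most $\la_n^{20}$ intervals, then $A+X[I]$ is $(n,i+1)$-good at $x$.

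\smallskip
(P3) If $A$ is $(n,g)$-good at $x$, then
\[ D_n(A,x;0,x)\le n^{-\gamma},\qquad \nabla_n(A,x)\le n^{\eta-1/2}. \]
The walk from $(A,x)$ moves a distance $\la_n^3\sqrt n$ within $n$ steps with probability at most $1/2$. Its expected time at $y$, before time $\ell_n^2$ and before leaving $B(x,\ell_n)$, is at most $n^\eta(1+|x-y|)^{2-d}$.

\smallskip
(P4) Let $\sigma^2(t)=\E|Y_t-Y_0|^2/t$ for the fresh walk $Y$. Then $|\sigma^2(t)-\frac12|\le\frac14-1/\log n$ for $n/2\le t\le n$.

\begin{lemma}\label{lem:base}
For every large $n$ there is an $\eps>0$ such that $P(n)$ holds for all $\eps$-weak repulsions.
\end{lemma}
\begin{proof}
Call $A$ good if $A\le in^3$ in $B(x,R_{n,i})$. Then (P1) is clear. Lazy simple random walks from neighboring points can be coupled so that their meeting time has tail $Ct^{-1/2}$, and then $\E d_n\le Cn^{-1/2}$. With the usual Green function bound, this gives (P3) and (P4) for simple random walk with room to spare, and hence for small $\eps$.

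For (P2), suppose that the time spent at a vertex $y$ of $B(x,R_{n,i}-2)$ is at most $T\ge\la_n$, and that $gn^3+2T\le1/\eps$. Then each visit to a neighbor of $y$ was followed by a jump to $y$ with conditional probability at least $1/(8d)$. So the time spent at that neighbor is at most $20dT$, except with probability $e^{-cT}$. Working outward from $z$, we bound the time spent in the whole ball by a number that does not depend on $\eps$.

For small $\eps$, each path of $\ell_n^2$ steps in $B(x,3R_{n,i+1})$ then has at least half of its simple random walk probability. Thus from $B(x,2R_{n,i+1})$ the process reaches $B(z,\ell_n)$ within $\ell_n^2$ steps with probability at least $c$. Except with probability $e^{-c\la_n}$, it therefore spends time at most $C\la_n^5\ell_n^4\le n^3$ in $B(x,2R_{n,i+1})$.
\end{proof}

\section{Intermediate Scales}

We now assume $P(b)$ for a large $b$, and work toward $P(n)$ for $n=b^M$. We climb from $b$ to $n$ through boundedly many \emph{levels}. Put $\la=\la_b$, $R_b=R_{b,0}$, $j_*=(M-1)/a$, and
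\begin{gather*}
Q=b^\eta,\qquad N=b^a,\qquad K=N^{10\theta},\qquad U=N^{1/10},\\
m_j=bN^j,\qquad L_j=\la^{30}\sqrt{m_j},\qquad h_j=b^{-\gamma}N^{\theta(2-j)}\qquad(0\le j\le j_*).
\end{gather*}
Thus $m_{j_*}=n$ and $1/n\le h_j\le N^{-99}$.

Constants $c,C$ may depend on all the parameters, but not on $b$ or $w$. The exception is that the exponents in $Q^C$ and $b^C$ depend only on $d$. We take $\eta$ so small that every $Q^C$ below is at most $N^{\theta/2}$. We write $f\lesssim f'$ for $f\le\la^Cf'$. An event is \emph{rare} if its probability is at most $e^{-c\la}$. A quantity is \emph{negligible} if it is at most $n^Cb^{-\kappa}$ with $C$ independent of $\kappa$. We take $\kappa>2dM$ so large that all negligible quantities below are at most $n^{-10d}$.

At level $j$ we cut time into \emph{blocks}, whose lengths are independent copies of a variable $\tau_j$, independent of the walk. Here $\tau_0$ is uniform on $(b/2,b]$, and $\tau_{j+1}$ is the sum of $\nu$ copies of $\tau_j$, with $\nu$ uniform on $(N/2,N]$. By induction $cm_j\le\tau_j\le m_j$ and $\Pr[\tau_j=t]\le C/m_j$, since a given $t$ ends a block with probability at most $C/m_j$. We drop the index $j$ when it is clear, and let $t_k$ be the end of the $k$th block. For any coupling,
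\begin{equation}\label{eq:end}
\Pr[X_\tau\ne X'_\tau]\le C\,\E d_m .
\end{equation}

Our reference process $Z$ is a concatenation of independent fresh walks, one for each block, each frozen if it moves a distance $\la^4\sqrt m$. Let $p_k$ be the law of $Z_{t_k}-Z_0$, and let $\sigma_j^2=\E|Z_\tau-Z_0|^2/\E\tau$. Let $\mu(A,x)$ be the mean displacement at time $\tau$ of the walk from $(A,x)$, frozen in the same way. Let $\bar\mu$ be $\mu$, shortened if necessary to length $h\sqrt m$. With $Y$ the fresh walk from $z$, put
\begin{align*}
\psi(A,z)&=\E\bigl[\bar\mu(A+Y[1,t_K],Y_{t_K});\ Y\text{ stays in }B(z,\la^5\sqrt{Km})\text{ until }t_K\bigr],\\
\Phi_l(A,y)&=\sum_{|z-y|\le\la^5\sqrt{Nm}}p_l(z-y)\,\psi(A,z).
\end{align*}
Roughly, $\Phi_l(A,y)$ is the push that $A$ gives to a walk from $y$ after $l+K$ blocks. The function $\psi(A,z)$ depends only on $A$ within distance $r_K=2\la^5\sqrt{Km}$ of $z$. It changes sign when $A$ and $z$ are reflected through a vertex, so $\psi(0,z)=0$.

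The \emph{conditions of level $j$ with constant $i$} are the following. Each concerns only the environment in a certain ball.
\begin{itemize}
\item \emph{Volume}, in $B(y,r)$ with $\sqrt m\le r\le\la^6\sqrt{Nm}$: at most $iQr^2/m$ cubes of a fixed grid of mesh $\sqrt m$ meet the support of $A$ in this ball.
\item \emph{Drift}, in $B(y,\la^6\sqrt{Nm})$: $|\Phi_l(A,y)|\le iN^{-21/40}h\sqrt m$ for $N/K\le l\le N$.
\end{itemize}
Say that $A$ is \emph{$j$-regular of rank $i$ on $V$} if it is $(b,i)$-good at every vertex of $V$ and satisfies, with constant $g+i$, all conditions of levels less than $j$ whose balls lie in $V$.

A \emph{$t$-piece} of a path runs for $t$ steps, or until it has moved a distance $\la\sqrt t$ if that happens first. Every path is cut into consecutive $t$-pieces. A state is \emph{$t$-diffusive} if $\sigma^2(t)\in[\frac15,1]$, the $t$-piece of the walk from this state reaches distance $\la\sqrt t$ with probability at most $1/n$, and its displacement $\xi$ satisfies
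\[ |\E\xi|\le\la^{-6}\sqrt t,\qquad |\E\,\xi\otimes\xi-\sigma^2(t)\,t\,\mathrm{Id}/d|\le t/\la . \]

\begin{proposition}\label{prp:levels}
There is a $G$, not depending on $g$ or $\kappa$, such that with $g_j=g-(j+1)G$, statement $\mathrm I_j$ holds for $j\le j_*$, and $\mathrm{II}_j$ and $\mathrm{III}_j$ hold for $j<j_*$.

$\mathrm I_j$. If $A$ is $j$-regular of rank $g_j$ on $B(x,L_j)$, then
\[ D_m(A,x;0,x)\le h,\qquad\nabla_m(A,x)\lesssim Q/\sqrt m,\qquad|\mu(A,x)|\lesssim N^{-2\theta}h\sqrt m, \]
and the walk from $(A,x)$ moves $\la^4\sqrt m$ within $m$ steps with negligible probability.

$\mathrm{II}_j$. If $\la^{30}b\le t\le N^{3/2}m$ and $A$ is $j$-regular of rank $g_{j+1}$ on $B(x,\la^2\sqrt t)$, then $(A,x)$ is $t$-diffusive.

$\mathrm{III}_j$. Let $N/K\le l\le N$. Changing an environment in a ball of radius $\la^C\sqrt{Um}$ changes $\Phi_l$ by at most $N^{-4/3}h\sqrt m$. Suppose that on $B(x,\la^6\sqrt{Um})$ the environment $A$ is $j$-regular of rank $g_{j+1}$, and $H$ satisfies the volume conditions of level $j$ with constant $2g$. If $F$ counts the steps of the $Um$-piece of the walk from $(A,x)$, then for every $y$,
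\[ |\E\Phi_l(H+F,y)-\Phi_l(H,y)|\le UN^{-3/2-1/30}h\sqrt m . \]
\end{proposition}

Statement $\mathrm I_0$ holds even with the smaller ball $B(x,\la^5\sqrt b)$. Indeed, to move $\la^4\sqrt b$ the walk must make $\la/2$ successive moves of size $\la^3\sqrt b$, and by (P2) and (P3) this has negligible probability. The rest follows from (P3), \eqref{eq:end} and $\mu(0,x)=0$. The next two sections carry out the induction on $j$.

\section{Occupation Times}

Hypothesis (P2) says nothing about a region where the walk has spent too much time, so we must show that such regions do not spread. We allow for a set $\Sigma$ of at most $J$ points, the \emph{spots}, near which we know nothing. The constant $J$ is fixed in Section~\ref{sec:spots}.

\begin{lemma}\label{lem:hit}
Suppose that up to a stopping time $\zeta$ the process $X$ follows the rule of the walk and stays in a ball of radius $R$. Suppose that before $\zeta$ its state is $t$-diffusive whenever $\la^{30}b\le t\le R^2/\la^9$ and its distance from $\Sigma$ exceeds $\rho+\la^2\sqrt t$. Let $r\ge\la^{25}\sqrt b$.

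(a) Let $r\le CR$ and $\dist(X_0,\Sigma)\ge(r+\la\rho)/C$. Then $(X_{r^2\cdot}-X_0)/r$, continued by Brownian motion after $\zeta$, is within $o(1)$ in law of Brownian motion with covariance $\sigma^2(r^2/\la^{10})\mathrm{Id}/d$, as $b\to\infty$. This uses only $t=r^2/\la^{10}$.

(b) If $r+\dist(y,\Sigma)\ge\la\rho$, then $X$ hits $B(y,r)$ by time $\zeta$ with probability at most $C(r/|X_0-y|)^{d-2-\eta/M}$.
\end{lemma}
\begin{proof}
(a) The $r^2/\la^{10}$-pieces have diameter $O(r/\la^4)$, and the means of $\la^{10}$ diffusive pieces add up to at most $r/\la$. If a spot is within $O(r)$ of $X_0$, then $\rho=o(r)$. So along subsequences the martingale invariance principle applies until the rescaled path nears one of finitely many points other than its start, and Brownian motion does not hit points.

(b) Fix a large $\Lambda$. Choose spheres around $y$ with radii in $[\Lambda^kr,2\Lambda^kr]$ at distance at least $c\Lambda^kr$ from $\Sigma$. Part (a) applies on each of them. From sphere $k$, the process therefore reaches sphere $k-1$ before sphere $k+1$ with probability at most $p=2(2/\Lambda)^{d-2}$. Hence $(2p)^k$ is a supermartingale along successive visits, and sphere $0$ is reached from sphere $k$ with probability at most $(2p)^k$.
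\end{proof}

The occupation measure of a diffusion is nearly harmonic. The next lemma is a Harnack inequality which assumes this only where the measure is small. Fix a smooth radial $\chi$ with $1_{B(0,1)}\le\chi\le1_{B(0,2)}$, and let $\mathsf P$ denote averaging over a unit ball.

\begin{lemma}\label{lem:harnack}
There is a $C_0=C_0(J)\ge200$ such that the following holds for every $C_1$ and all $\Lambda\ge\Lambda_0(J,C_1)$. Let $\pi$ be a measure on $\mathbb R^d$ with $\pi(B(0,\Lambda/C_1))\le C_1\Lambda^2$, and let $f=\chi*\pi$. Call $y$ \emph{clear} if $f(y)\le1$ and $\dist(y,\Sigma)\ge200$. Suppose that

(i) $|f-\mathsf Pf|\le\Lambda^{-d}$ at the clear points of $B(0,5\Lambda)$, and

(ii) $|\int\chi((z-y)/s)(f-\mathsf Pf)(z)\,dz|\le\Lambda^{-d}$ whenever $|y|\le\Lambda$, $10\le s\le\Lambda$, and all $z$ with $s-5\le|z-y|\le2s+5$ are clear.

\noindent Then $f(y)\le1$ whenever $|y|\le\Lambda$ and $\dist(y,\Sigma)\ge C_0$.
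\end{lemma}
\begin{proof}
Let $\tilde f=\min(f,1)$ and $\nu=\tilde f-\mathsf P\tilde f$. Then $|\nu|\le1$, and $\nu\ge-\Lambda^{-d}$ in $B(0,5\Lambda)\setminus\Sigma^{200}$. Also
\begin{equation}\label{eq:heavy}
f(y)>1\quad\text{implies}\quad\int_{B(y,3)}\tilde f\ge c,
\end{equation}
because some nearby ball of radius $1/2$ then has $\pi$-measure at least $c$.

Let $\varphi(z)=(|z|^{2-d}-5^{2-d})_+^2$, modified inside $B(0,1/(4C_1))$ so as to be smooth and positive there. Outside that ball $\varphi$ is subharmonic, strictly so for $|z|<5$. Thus
\[ \int\varphi(z/\Lambda)\,\nu(z)\,dz\le C-c\Lambda^{-2}\int_{B(0,4\Lambda)}\tilde f . \]
The negative part of $\nu$ has bounded integral over $B(0,5\Lambda)$. So over $B(0,4\Lambda)$ we have $\int|\nu|\le C$ and $\int\tilde f\le C\Lambda^2$.

Let $u$ be the Newtonian potential of $\chi$. The kernel $k=u-\mathsf Pu$ is nonnegative, compactly supported, and positive near $0$. For $|y|\le5\Lambda/4$,
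\begin{equation}\label{eq:pot}
k*\tilde f(y)=\int u(z-y)\,\chi(2z/3\Lambda)\,\nu(z)\,dz+O(\Lambda^{2-d}),
\end{equation}
because applying $1-\mathsf P$ to $u(z-y)\chi(2z/3\Lambda)$ gives $k(z-y)+O(\Lambda^{-d})$.

Suppose that the lemma fails along a sequence $\Lambda\to\infty$, and move the offending point to the origin. Pass to a subsequence along which $\Sigma$ converges locally and $\tilde f,\nu$ converge weakly, and keep the same names for the limits. Then $\nu$ is integrable and $v=k*\tilde f=u*\nu$ by \eqref{eq:pot}, so $v$ tends to zero at infinity. By \eqref{eq:heavy}, every compact set far enough from the origin is eventually clear. Now (i) shows that $\nu$ has compact support, and (ii) shows that $\int\nu=0$.

Hence $v$ has mean zero on large spheres, and being nonnegative it vanishes near infinity. It is superharmonic off $\Sigma^{202}$. If $C_0$ is large then some ray from the origin avoids $\Sigma^{210}$, so $v=0$ on $B(0,4)$ by the strong minimum principle. This contradicts \eqref{eq:heavy}.
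\end{proof}

We apply this in the following setting. Let $1\le j\le j_*$, and assume $\mathrm{II}_k$ and $\mathrm{III}_k$ for $k<j$. Let $L_1\le R\le CL_j$, $V=B(x,100R)$ and $10R_b\le\rho\le R/\la^{10}$. Let $A$ and $A'$ be $j$-regular of rank $i<g_j$ on $V\setminus\Sigma_0^\rho$. Let $X$ follow the rule for the source $A'$ in $B(x,200R)$, with an adversary outside.

A vertex $y\in V\setminus\Sigma_0^\rho$ \emph{fails} when the conclusion of (P2) at scale $b$ is first violated at $y$ for the target $A$ or $A'$. Here we use the least index for which both are good at $y$. Failure of $y$ has probability at most $2b^{-\kappa}$. A ball $B(y,r)$ is \emph{light} at time $t$ if
\[ \sum_{s\le t}\chi((X_s-y)/r)\le\la^5r^2. \]

\begin{lemma}\label{lem:occ}
Let $C_*=100^gM^{10}$. Outside a rare event the following holds for all $t$ and all $\Sigma\supset\Sigma_0$ with at most $J$ points. Suppose that by time $t$ all failed vertices lie in $\Sigma^\rho$, and the time spent in some ball $B(z,R/C_*)$ with $z\in B(x,R)$ is at most $C_*\la^5R^2$. Then for balls inside $B(x,10R)$:

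(a) Every ball $B(y,\ell_b)$ that avoids $\Sigma^{\la\rho}$ is light.

(b) If $r\ge\ell_b$ and $B(y,3r)$ avoids $\Sigma^{\la\rho}$, then $X$ has crossed from $B(y,r)$ to the outside of $B(y,2r)$ at most $C\la^{15}$ times.

(c) Let $I\subset[1,t]$ be a union of at most $\la^{21}$ intervals. Take a condition of level $k<j$ such that $X[I]$ vanishes on the part of its ball in $\Sigma^{\la\rho}$. Adding $X[I]$ to $A$ or $A'$ raises the constant in this condition by at most $1$.

In particular, for $s\le t$, both $A+X[s,t]$ and $A'+X[s,t]$ are $j$-regular of rank $i+1$ on $B(x,10R)\setminus\Sigma^{2\la\rho}$.
\end{lemma}
\begin{proof}
We will apply concentration inequalities to those pieces whose starting states have a stated property, such as being diffusive. These estimates hold unconditionally. Their centers and radii can be confined to a grid of mesh $1/n$, so they all hold outside one rare event. The rest of the argument is deterministic.

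The \emph{rungs} are the radii $\ell_b\Lambda_1^k$, $k\ge0$, where $\Lambda_1$ is a large constant. A ball $B(y,r)$ is \emph{settled} if it is light and, for all $s\le t$, both $A+X[1,s]$ and $A'+X[1,s]$ are $j$-regular of rank $i+1$ on $B(y,10r)$.

\emph{Step 1.} We show that (a)--(c) follow from this statement:
\begin{equation}\label{eq:settled}
\begin{gathered}
B(y,r)\text{ is settled for all rungs }r\le R/C\\
\text{and all }y\in B(x,12R)\text{ with }\dist(y,\Sigma)\ge C(r+\rho).
\end{gathered}
\end{equation}
Part (a) is immediate. Let $\la^{30}b\le u\le R^2/\la^5$ and $r\ge\ell_b+\la^2\sqrt u$. Consider the $u$-pieces that start in $B(y,r)\subset B(x,11R)$, at distance at least $C(\rho+\la^2\sqrt u)$ from $\Sigma$. They are diffusive by $\mathrm{II}_{j-1}$, and we claim that
\begin{equation}\label{eq:count}
\text{their number is at most }C\la^5r^2/u .
\end{equation}
Indeed, among the first $k\ge\la$ diffusive pieces that start in a given ball, at least half last $u$ steps. This proves \eqref{eq:count} for the inner half of a light ball. In general, cover the region by such halves, using boundedly many of each rung for each spot, and add up.

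Taking $u=r^2/\la^{10}$ in \eqref{eq:count} gives (b).

A volume condition of level $k$ holds trivially with constant $1$ if $r\le cQ^{1/d}\sqrt{m_k}$. Otherwise take $u=\la^{30}m_k$. Each piece counted in \eqref{eq:count} meets at most $\la^C$ cubes. The other pieces lie in $\Sigma^{\la\rho}$ or within $C\la^2\sqrt u$ of $\Sigma$, and the latter set meets at most $\la^C$ cubes. This proves (c) for volume.

For a drift condition take $u=Um_k$, and work in units of $h_k\sqrt{m_k}$. Call a piece \emph{proper} if it is diffusive and the hypotheses of $\mathrm{III}_k$ hold at its start, with $H$ the target plus the path so far. By \eqref{eq:settled} and \eqref{eq:count}, at most $QN/U$ pieces start in the ball of the condition farther than $C(\rho+\la^6\sqrt u)$ from $\Sigma$, and all of them are proper. Number the proper pieces that start in this region. For a fixed $\Sigma$ and a fixed set of indices, add the chosen pieces to the target one at a time. By $\mathrm{III}_k$ and Azuma's inequality, the total change in $\Phi_l$ is at most
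\[ QN^{-1/2-1/30}+N^{-2/3}, \]
except with probability $\exp(-cN^{1/3})$. This survives a union bound over $\Sigma$ and over all index sets made of $\la^{21}$ intervals. What remains of $X[I]$ in the ball consists of at most $2\la^{21}$ partial pieces, and of steps within $C\la^6\sqrt u$ of $\Sigma$. These change $\Phi_l$ by $\lesssim N^{-4/3}$. The sum is less than $N^{-21/40}$.

\emph{Step 2.} Let $r$ be a rung with the property that every light ball $B(y,r)$ with $B(y,100r)\subset V\setminus\Sigma^\rho$ is settled. Measure lengths in units of $r$, and let $\pi$ be the occupation measure up to time $t$ divided by $\la^5r^2$. We check (i) and (ii) of Lemma~\ref{lem:harnack}, for bounded $\Lambda$, around any center $z$ with $B(z,(5\Lambda+100)r)\subset V$. We assume that $r\ge\rho$, or else that this ball avoids $\Sigma^\rho$, in which case we ignore the spots.

If $y$ is clear then $B(y,r)$ is settled, so the states in $B(y,9r)$ are $u$-diffusive for $u=r^2/\la^{10}$. By Lemma~\ref{lem:hit}(a), from $B(y,5r)$ the process has probability at least $c$ either to spend $cr^2$ of its next $r^2$ steps in $B(y,r)$ or to meet a state in $B(y,9r)$ that is not diffusive. Hence it has spent time at most $C\la^5r^2$ in $B(y,5r)$, and at most $C\la^{15}$ of its $u$-pieces start in $B(y,4r)$.

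By Newton's theorem, $\chi-\mathsf P\chi$ is the Laplacian of a smooth function supported in $B(0,3)$. So each quantity in (i) and (ii) has the form $\int\Delta\varphi\,d\pi$, where $\varphi$ has bounded derivatives and its gradient is supported within distance $3$ of boundedly many clear points. For each piece take the increment of $\varphi$, and subtract $\sigma^2(u)/(2dr^2)$ times the sum of $\Delta\varphi$ along the piece. The result is $O(\la^{-4})$, and by Taylor's formula its conditional mean is $o(\la^{-10})$ if the piece is diffusive. Only $C\la^{15}$ pieces contribute, so by Azuma's inequality the total is $o(\la^5)$. The increments of $\varphi$ telescope, and we get $\int\Delta\varphi\,d\pi=o(1)$.

\emph{Step 3.} We show by induction that every rung $r$ has the property in Step 2, and that for $y$ as in that property, all balls of lower rungs centered in $B(y,15r)$ are settled too. For $r=\ell_b$ this holds because no vertex of $B(y,10r)$ has failed and the only conditions involved are trivial. Suppose it holds for $r$, and let $B(y,\Lambda_1r)$ be light. By Step 2 and Lemma~\ref{lem:harnack} with $\Lambda=15\Lambda_1$, all balls of radius $r$ centered in $B(y,15\Lambda_1r)$ are light. So they are settled, as are those of lower rungs. Now Step 1, with $(y,\Lambda_1r)$ in place of $(x,R)$ and with no spots, shows that $B(y,\Lambda_1r)$ is settled.

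\emph{Step 4.} Take a rung $r$ with $\Lambda_1\le R/r<\Lambda_1^2$. Lemma~\ref{lem:harnack}, centered at the point $z$ of the hypothesis, shows that $B(y,r)$ is light for $y\in B(x,13R)$ with $\dist(y,\Sigma)\ge C_0r$. Every point of $B(x,13R)$ is within $C(J)r$ of such a $y$. So another application of Lemma~\ref{lem:harnack}, centered at $y$, gives the same statement for the next lower rung. Continue down to the last rung that is at least $\rho$. Step 3 now gives \eqref{eq:settled}.
\end{proof}

\section{From One Level to the Next}

Fix $j<j_*$, write $m'=Nm$, and assume $\mathrm I_j$ together with all statements of lower levels. We prove $\mathrm{II}_j$, $\mathrm I_{j+1}$ and $\mathrm{III}_j$.

By \eqref{eq:end}, a block started from a state as in $\mathrm I_j$ has mean displacement $O(\la^4h\sqrt m)$ and covariance $\sigma_j^2\,\E\tau\,\mathrm{Id}/d+O(\la^8hm)$. Here $\sigma_j^2\in[\frac14,\frac34]$, by (P4) and by \eqref{eq:sigma} below for the lower levels.

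\begin{lemma}\label{lem:close}
Let $A$ and $A'$ be $j$-regular of rank $i<g_j$ on $V$. Run the walk $X$ from $(A',x)$ for $N^2m$ steps, or until it comes within $\la L_j$ of the complement of $V$ (within $\la^6\sqrt b$ if $j=0$). Except with negligible probability, every $A+X[s,t]$ is $j$-regular of rank $i+1$ on $V$.
\end{lemma}
\begin{proof}
Let $\zeta$ be the first time that the time spent in some ball of radius $L_j$ exceeds $\la^5L_j^2$. Before $\zeta$ the conclusion holds for both targets $A$ and $A'$. This is (P2) if $j=0$. If $j\ge1$ it is Lemma~\ref{lem:occ} with $R=L_j$ and no spots, since failures are negligible.

So the moment estimates above hold for blocks that start before $\zeta$. For $d\ge3$ the Laplacian of $(1+|z|^2)^{-1/4}$ is at most $-c(1+|z|^2)^{-5/4}$. As $h\le N^{-99}$, Taylor's formula shows that $(1+|X_{t_k}-y|^2/L_j^2)^{-1/4}$ is a supermartingale for every $y$ within $N^3\sqrt m$ of $x$, up to negligible events. It loses $cm/L_j^2$ on average in each block that starts in $B(y,2L_j)$. By Khasminskii's bound there are at most $C\la L_j^2/m$ such blocks, so $\zeta$ is not reached.
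\end{proof}

Every environment in the rest of this section comes from boundedly many applications of Lemma~\ref{lem:close}. We take $G$ larger than their number, and say \emph{regular} for $j$-regular of the appropriate rank. The walks stay well inside the balls named in Proposition~\ref{prp:levels}, by \eqref{eq:move} below. Negligible errors are absorbed in the bounds without further mention. Note that $A+\delta_c$ is regular along with $A$, since $\delta_c$ is the first step of a fresh walk with probability at least $1/(4d)$.

Consider two processes with the same starting point, each of whose blocks is a walk from a regular state. The process $Z$ is one example. At the start of each block, couple the next $m$ steps optimally, and only then draw the length of the block. By $\mathrm I_j$ and \eqref{eq:end}, for $k\le N^2$,
\begin{equation}\label{eq:couple}
\begin{gathered}
\Pr[\text{they agree at }t_1,\dots,t_k]\ge1-Ckh,\\
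\E[(S/m)^{3/4};\text{ they agree at }t_1,\dots,t_k]\le2kh,
\end{gathered}
\end{equation}
where $S$ counts the disagreements in these $k$ couplings.

Let $\la^{30}m\le t\le N^{3/2}m$. Freedman's inequality for the blocks shows that
\begin{equation}\label{eq:move}
\Pr\Bigl[\max_{s\le t}|X_s-X_0|\ge\la\sqrt t\Bigr]\text{ is negligible.}
\end{equation}
Processes that agree at the ends of blocks are always within $2\la^4\sqrt m$ of each other. Comparing the fresh walk with $Z$ and using Wald's identity, we get
\begin{equation}\label{eq:sigma}
\sigma^2(t)=\sigma_j^2+O\bigl(\la^5\sqrt{m/t}+1/N\bigr),\qquad\text{and so}\qquad|\sigma_{j+1}^2-\sigma_j^2|\lesssim N^{-1/2}.
\end{equation}
Comparing the walk from $(A,x)$ with the fresh walk, which is centered and isotropic, we get $\mathrm{II}_j$. (For $j\ge1$ and $t\le N^{1/2}m$, use $\mathrm{II}_{j-1}$.) The last assertion of $\mathrm I_{j+1}$ follows from \eqref{eq:move}.

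\begin{lemma}\label{lem:green}
Let $m\le t\le m'$, and let $A$ be regular on $B(x,\la^6\sqrt t+\la^2L_j)$. In its first $t$ steps the walk from $(A,x)$ spends expected time at most $Q^3(1+|x-y|)^{2-d}$ at $y$. Except with negligible probability,
\begin{equation}\label{eq:spread}
\sum_{s\le m}(1+|X_s-y|)^{-1}\le Q^4\sqrt m\qquad\text{for all }y.
\end{equation}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:hit} applies with no spots. Let $r=\la^{25}\sqrt b$, and consider the excursions from $B(y,r)$ to the outside of $B(y,Cr)$. By part (a) each lasts less than $\ell_b^2$ steps, outside a rare event. By (P3), one that starts at $z$ spends expected time at most $Q(1+|z-y|)^{2-d}$ at $y$. By part (b) the first one occurs with probability at most $CQ(r/|x-y|)^{d-2}$, and each is followed by another with probability at most $1/2$. This gives the first claim. It follows that the sum in \eqref{eq:spread} has conditional expected further increase $\lesssim Q^3\sqrt m$ at all times, and Khasminskii's bound applies.
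\end{proof}

\begin{lemma}\label{lem:smooth}
Let $Q^6\le k\le N^2$, and let $q_k$ be the law of $(Z_{t_k}-Z_0,t_k)$. Let $\partial$ be a product of $\alpha$ unit differences in space and $\alpha'$ in time, with $\alpha+\alpha'\le2$. Then $\|\partial q_k\|_1\lesssim(km)^{-\alpha/2}(\sqrt k\,m)^{-\alpha'}$. If $\alpha'=0$, then $\|\partial p_k\|_\infty\le C(km)^{-(d+\alpha)/2}$.
\end{lemma}
\begin{proof}
Let $\phi(\xi,\omega)$ be the characteristic function of $q_1$. Suppose first that $|\xi|_\infty\le\la^{-3}/\sqrt m$ and $|\omega|\le1/(2m)$. Space and time are uncorrelated, $\tau$ has variance at least $cm^2$, and the displacement has second moment of order $m$ and size at most $\la^4\sqrt m+1$. On the smaller range $|\xi|_\infty\le\la^{-5}/\sqrt m$ the phase is thus bounded by $1$, and $|\phi|\le\exp(-cm|\xi|^2-cm^2\omega^2)$.

We claim that $|\phi|\le1-Q^{-5}$ at all other frequencies. If $|\xi|_\infty\le\la^{-5}/\sqrt m$ and $|\omega|\ge1/(2m)$, then $|\phi|\le|\E e^{i\omega\tau}|+o(1)\le1-c$, because $\Pr[\tau=t]\le C/m$. By \eqref{eq:end} and the bound on $\nabla_m$, a unit shift in space changes $q_1$ by $\lesssim Q/\sqrt m$ in total variation. So $|\phi|\le1/2$ for $|\xi|_\infty\ge Q^2/\sqrt m$. The remaining $\xi$ are brought into this range by multiplying by an integer $s\le2\la^5Q^2$, and $1-|\phi(s\xi,s\omega)|^2\le s^2(1-|\phi(\xi,\omega)|^2)$.

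Fourier inversion now gives the bounds in the supremum norm. The $\ell^1$ bounds follow because, by Azuma's inequality, $q_k$ is concentrated within $\la^5\sqrt{km}$ in space and $\la\sqrt k\,m$ in time of its mean, outside a rare event.
\end{proof}

Suppose that $H$ satisfies the volume conditions of level $j$, with constant $2g$, in $B(Z_0,3\la^5\sqrt{km})$, where $1\le k\le CN$. Multiplying $\|p_k\|_\infty$ by a volume, we get for $r\ge\sqrt m$
\begin{equation}\label{eq:near}
\Pr[Z_{t_k}\text{ is within }r\text{ of the support of }H]\le Q^C(r^2/m)^{d/2}k^{-1/2}.
\end{equation}
(The bound is trivial if $k<Q^6$ or $k<r^2/m$.)

The next lemma is the heart of the proof. A change in one block affects the future through the endpoint of the block and through the cells that the block has used. We show that the second effect is of lower order, since $9/16>1/2$. This is the reason for the exponent $3/4$ in $d_m$.

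Let $\Psi$ be $1$-Lipschitz for $d_{m'}$, and fix the entries of the sequence before time $u$. Let $X$ and $X'$ be the walks from regular states $(A,x)$ and $(A',x')$. Let $H$ be regular, and let $(H',x')$ be either $(H,x)$ or one of its perturbations in the definition of $\nabla$. Let $v$ be the expected value of $\Psi$ when $X_0,\dots,X_\tau$ is placed at times $u,\dots,u+\tau$ and continued by the walk from $(H+X[1,\tau],X_\tau)$. Define $v'$ in the same way from $X'$ and $H'$.

\begin{lemma}\label{lem:block}
Suppose that $\nabla_{m'}\le W/\sqrt{m'}$ at regular states, where $W\ge1$. Let $D=\max(D_m(A,x;A',x'),1/n)$. Then
\[ |\E v-\E v'|\lesssim\frac{|\E X_\tau-\E X'_\tau|}{\sqrt{m'}}+Q^CN^{-9/16}W^{3/4}D . \]
\end{lemma}
\begin{proof}
Let $f_k(y,s)$ be the expected value of $\Psi$ when $Z$ starts from $y$ at time $u+s$, and all entries from time $u$ to the end of the $k$th block of $Z$ are replaced by $0$. By \eqref{eq:couple}, with $k_0=Q^6$,
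\[ v=f_{k_0}(X_\tau,\tau)+O(Q^5N^{-3/4}), \]
and likewise for $v'$. The difference $f_k-f_{2k}$ is an average, with respect to $q_k$, of translates of a function bounded by $(k/N)^{3/4}$, and $f_k$ is constant for $k\ge CN$. Apply Lemma~\ref{lem:smooth} and sum over $k=k_0,2k_0,\dots$. In units of $\sqrt m$ for space and $m$ for time, $f_{k_0}$ has first differences $\lesssim N^{-1/2}$ and second differences $\lesssim N^{-3/4}$. So there is an affine function $f$, with spatial slope $\lesssim1/\sqrt{m'}$, such that
\[ e=v-f(X_\tau,\tau)\qquad\text{and}\qquad e'=v'-f(X'_\tau,\tau) \]
have size at most $Q^6N^{-3/4}$. The affine part gives the first term of the lemma.

Couple $X$ and $X'$ optimally for $m$ steps, with $S$ disagreements, and then draw $\tau$. We pass from $v$ to $v'$ in three stages. Changing the entries of the block costs at most $(S/m')^{3/4}$. Moving the walker from $X_\tau$ to $X'_\tau$ costs at most $|X_\tau-X'_\tau|_1W/\sqrt{m'}$. Finally the two environments differ only next to the at most $2S$ points $y$ occupied at times of disagreement. By Lemmas~\ref{lem:kick}, \ref{lem:close} and~\ref{lem:green}, changing the environment costs at most
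\[ \frac{CQ^3W}{\sqrt{m'}}\sum_y(1+|X'_\tau-y|)^{-1}. \]
On averaging over $\tau$, both this sum and $|X_\tau-X'_\tau|$ are at most $Q^CS/\sqrt m$, by \eqref{eq:spread} and $\Pr[\tau=t]\le C/m$. Thus the average of $|e-e'|$ over $\tau$ is at most
\[ \min\bigl(2Q^6N^{-3/4},\ (S/m')^{3/4}+Q^CWN^{-1/2}S/m\bigr)\le Q^CN^{-9/16}W^{3/4}(S/m)^{3/4}, \]
where we used $\min(s,t)\le s^{1/4}t^{3/4}$. Take expectations.
\end{proof}

\begin{proof}[Proof of $\mathrm I_{j+1}$]
\emph{The effect of one push.} Apply Lemma~\ref{lem:block} with $H=A$ and $H'=A'$. Here $D\lesssim Q/\sqrt m$, and $|\E X_\tau-\E X'_\tau|\lesssim\sqrt mD$ by \eqref{eq:end}. So a bound $W$ on $\sqrt{m'}\,\nabla_{m'}$ gives the new bound
\[ \la^CQ+Q^CN^{-1/16}W^{3/4}\le\la^CQ+W^{3/4}, \]
for states whose rank is lower by a constant and whose ball is wider by $\la^7\sqrt{m'}$. Start from the trivial bound $W=2\sqrt n$. After $O(\log(M/\eta))$ iterations we have $W\lesssim Q$.

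\emph{The distance to the fresh walk.} Let $X$ be the walk from $(A,x)$. Let $v_k$ be the expected value of $\Psi$ when $X_0,\dots,X_{t_k}$ is continued by the walk from $(X[1,t_k],X_{t_k})$. Then $v_0$ is the expectation for the fresh walk, and $v_k=\Psi(X)$ for $k\ge CN$. The conditional mean of $v_{k+1}-v_k$ is negligible unless $X_{t_k}$ is within $2\la^4\sqrt m$ of the support of $A$. By \eqref{eq:couple} and \eqref{eq:near}, this happens for at most $Q^C\sqrt N$ values of $k$ on average. For these we use Lemma~\ref{lem:block}, with the two blocks generated in $A+X[1,t_k]$ and in $X[1,t_k]$, and with $H=H'=X[1,t_k]$. By $\mathrm I_j$,
\[ D_{m'}(A,x;0,x)\le Q^C\sqrt N\bigl(N^{-1/2-2\theta}+N^{-9/16}\bigr)h\le N^{-\theta}h=h_{j+1}. \]

\emph{The drift.} We first note that $\bar\mu$ is stable. Let regular $H$ and $H'$ differ only next to $2S$ points $y$. Each coordinate of the average over $\tau$ of $X_\tau-X_0$, truncated at $\la^4\sqrt m$, has Lipschitz constant $\lesssim\sqrt m$ for $d_m$. So Lemmas~\ref{lem:kick} and~\ref{lem:green} give
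\[ |\bar\mu(H,z)-\bar\mu(H',z)|\le\min\Bigl(2h\sqrt m,\ Q^C\sum_y(1+|z-y|)^{-1}\Bigr). \]
Suppose that $H$ and $H'$ come from the coupling \eqref{eq:couple} with $k\le N$, and that $z$ is spread out enough for the last sum to average at most $Q^CS/\sqrt m$. Interpolating as before,
\begin{equation}\label{eq:stable}
\E|\bar\mu(H,z)-\bar\mu(H',z)|\le Q^CNh^{5/4}\sqrt m\le N^{-20}h\sqrt m .
\end{equation}
By \eqref{eq:spread}, this applies when $z$ is the common endpoint of the last block.

By the definition of $\tau_{j+1}$, the drift at level $j+1$ is
\[ \sum_{k<N}\Pr[\nu>k]\,\E\bar\mu(A+X[1,t_k],X_{t_k}). \]
We bound the terms in units of $h\sqrt m$. Say that a point is \emph{near} an environment if it is within $C\la^4\sqrt m$ of its support.

For $k\le2N/K$, use \eqref{eq:stable} to replace $X$ by a fresh walk. Without $A$ the expectation would vanish by symmetry, and $A$ matters only if the endpoint is near it. By \eqref{eq:near} the term is at most $Q^C(1+k)^{-1/2}$.

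For larger $k$, replace $X$ by a fresh walk of $k-K$ blocks followed by an independent fresh walk of $K$ blocks. Let $F_1$ and $F_2$ count their steps, and let $z$ be the final point. By symmetry $\bar\mu(F_1+F_2,z)$ and $\bar\mu(F_2,z)$ have mean zero. The combination
\[ \bar\mu(A+F_1+F_2,z)-\bar\mu(F_1+F_2,z)-\bar\mu(A+F_2,z)+\bar\mu(F_2,z) \]
vanishes unless $z$ is near both $A$ and $F_1$. In that case the end of some block $l\le k-K$ is near $A$ and within $C\la^4\sqrt m$ of $z$. By \eqref{eq:couple}, \eqref{eq:near} and Lemma~\ref{lem:smooth}, this has probability at most
\[ Q^C\sum_{l\le k-K}(1+l)^{-1/2}(k-l)^{-3/2}\le Q^C(kK)^{-1/2}. \]
By \eqref{eq:couple}, $\E\bar\mu(A+F_2,z)=\Phi_{k-K}(A,x)+O(Nh)$, and the drift condition bounds this by $3gN^{-21/40}$.

The total is at most $Q^C\sqrt N(K^{-1/2}+N^{-1/40})\le N^{1/2-3\theta}$. In the original units this is $N^{-2\theta}h_{j+1}\sqrt{m'}$.
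\end{proof}

\begin{proof}[Proof of $\mathrm{III}_j$]
We again use units of $h\sqrt m$. The first claim holds because $|\psi|\le1$ and $(UK/N)^{3/2}\le N^{-1.34}$, by the bound on $\|p_l\|_\infty$.

The quantity $\psi(H+F,z)-\psi(H,z)-\psi(F,z)$ vanishes unless $z$ is within $r_K$ of both supports. Then $z$ is within $2r_K$ of the end of a block, which in turn is within $3r_K$ of the support of $H$. By \eqref{eq:near} there are on average at most $Q^CK^{d/2}\sqrt U$ such blocks. Hence
\[ |\E\Phi_l(H+F,y)-\Phi_l(H,y)-\E\Phi_l(F,y)|\le Q^C(K/N)^{3/2}K^d\sqrt U\le\tfrac12UN^{-3/2-1/30}. \]

In $\E\Phi_l(F,y)$ we may replace $F$ by the steps $F'$ of a fresh piece from $x$, with error $O(N^{-20})$. This is \eqref{eq:stable}, which applies because $p_l\le Cm^{-d/2}$. The function $z\mapsto\E\psi(F',x+z)$ is odd and is supported in a ball of radius $\lesssim\sqrt{Um}$. Its sum is zero, so we may subtract $p_l(x-y)$ from the weights. The bound on the gradient of $p_l$ gives $|\E\Phi_l(F',y)|\lesssim(U/l)^{(d+1)/2}\le N^{-7/4}$.
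\end{proof}

This completes the proof of Proposition~\ref{prp:levels}.

\section{Spots}\label{sec:spots}

So far our exceptional events have probability about $b^{-\kappa}$, while $P(n)$ asks for $n^{-\kappa}$. We must therefore tolerate a few failures. We set aside the steps made near them, and use the repulsion to show that there are not many such steps.

Let $\bar A(x)$ be the average of $A$ over the $2d$ cells $c(x,\cdot)$. Define the energy of $A$ by
\[ \En(A)=\frac1{4d}\sum_{\text{edges }xy}(A(x)-A(y))^2\qquad\text{or}\qquad\En(A)=\frac14\sum_x\sum_{e\ni x}(A(e)-\bar A(x))^2 \]
for site or bond repulsion. With $c=c(x,y)$, and $\alpha=1$ or $1/2$ respectively, expanding the squares gives
\begin{equation}\label{eq:energy}
\En(A+\delta_c)-\En(A)=\bigl(A(c)-\bar A(x)\bigr)+\alpha\bigl(\bar A(x)-\bar A(y)\bigr)+O(1).
\end{equation}
Since $w$ is nonincreasing, the first term has mean at most zero when the walk jumps from the state $(A,x)$. The second term telescopes along a path, up to $O(1)$ per jump.

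Let $\rho_i=\la^{5i}b^{4d+6}$. Let $J_0=0$, $J_{i+1}=2J_i+1+4M+2\kappa M+4M^{40}$, and $J=J_g+1$. Let $\alpha_0=dM$ and $\alpha_{k+1}=1+(1-\frac1{2d})\alpha_k$. Let $k_*-1$ be the first index with $\alpha_k\le2d+1$, and put $g=(j_*+1)G+k_*+2$.

We declare $A$ to be \emph{$(n,i)$-good at $x$} if $A=\hat A+A^\circ$ on $B(x,2R_{n,0})$, for environments $\hat A$ and $A^\circ$ with these properties.
\begin{enumerate}
\item $A^\circ$ is supported within $\rho_i$ of at most $J_i$ spots, and $\En(A^\circ)\le\la^{50i}b^{20d^2}$.
\item $\hat A$ satisfies, with constant $i$, all conditions of levels less than $j_*$ whose balls lie in $B(x,R_{n,i})$.
\item $\hat A$ is $(b,k_*)$-good at all vertices of $B(x,R_{n,i})$. For $k<k_*$ it is $(b,k)$-good at all but at most $ib^{\alpha_k}$ of them.
\end{enumerate}

Let $A$ and $A'$ be $(n,i)$-good at $x$, with $i\le g$, and let $X$ be as in (P2). Lemma~\ref{lem:occ} applies to the target $\hat A$ and the source $A'$, with $j=j_*$, rank $k_*$, $R=R_{n,i}/100$ and $\rho=2\rho_i$. Let $t$ and $\Sigma$ be as in that lemma, and put $\rho'=\la^3\rho$. Let $\Gamma$ consist of the points of $\Sigma$ whose component in $\Sigma^{5\rho'}$ meets $B(x,3R)$. Whenever $X$ is in $\Gamma^{\rho'}$, we \emph{set aside} its steps until it next leaves $\Gamma^{4\rho'}$. Let $A^\circ_s$ be $A'^\circ$ plus the steps set aside by time $s$.

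\begin{lemma}\label{lem:aside}
Outside a rare event the following hold up to time $t$.

(a) The steps set aside form at most $C\la^{15}$ intervals.

(b) Always $\En(A^\circ_s)\le E$, where $E=2\En(A'^\circ)+b^{20d^2}$. The time spent in $\Gamma^{5\rho'}$ is at most $b^C$.

(c) Let $I\subset[1,t]$ be a union of at most $\la_n^{20}$ intervals, and let $I'$ be the part not set aside. Call $y$ \emph{crowded} if $X_s\in B(y,5R_b)$ for more than $\la^{20}/2$ endpoints $s$ of $I$, and suppose that all crowded vertices lie in $\Sigma^\rho$. Then $\hat A+X[I']$ satisfies the conditions in $B(x,2R)$ with constant $i+1$. For $y\in B(x,2R)$, either $X[I']$ vanishes on $B(y,2R_b)$, or $y\notin\Sigma^{\rho'/2}$. In the second case, if $\hat A$ and $\hat A'$ are $(b,k)$-good at $y$, with $k\le k_*$, then $\hat A+X[I']$ is $(b,k+1)$-good at $y$.
\end{lemma}
\begin{proof}
(a) Each completed interval contains a crossing, as in Lemma~\ref{lem:occ}(b), of one of boundedly many annuli of radius $\rho'/4$ centered at distance about $2\rho'$ from $\Sigma$.

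(b) There are polynomially many choices of $\Gamma$, so we may fix it. As long as $\En(A^\circ_s)\le2E$, the values of $A^\circ_s$ on adjacent cells differ by at most $C\sqrt E$. Its support lies in boundedly many balls of radius $5\rho'$. So its maximum is at most $C\rho'\sqrt E$, and the number of jumps set aside is at most $T=C\rho'^{d+1}\sqrt E$.

During these jumps, the environment seen by the walker is $A^\circ_s$ plus a part that is at most $b^5$, by (P1) and Lemma~\ref{lem:occ}(a). Apply \eqref{eq:energy} to $A^\circ_s$. The first term has conditional mean at most $b^5$ and size at most $C\sqrt E$. The second telescopes over each interval. By Azuma's inequality, stopped when any of these bounds fails,
\[ \En(A^\circ_s)\le\En(A'^\circ)+Cb^5T+\la\sqrt{TE}+C\la^{15}\rho'\sqrt E \]
outside a rare event. This is less than $E$, because $\sqrt E\ge b^6\rho'^{d+1}$. So the energy never passes $E$, and at most $T\le b^C$ jumps are set aside. Outside a rare event at most $3T$ steps are set aside. Lemma~\ref{lem:occ}(a) bounds the remaining time in $\Gamma^{5\rho'}$.

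(c) Within $B(x,3R)$ the steps of $I'$ avoid $\Sigma^{\rho'-2}$. This gives the dichotomy, and Lemma~\ref{lem:occ}(c) gives the conditions. In the second case $y$ has not failed, $B(y,\ell_b)$ is light, and $A'=\hat A'$ on $B(y,2R_b)$. By Lemma~\ref{lem:occ}(b), the steps that touch $B(y,2R_b)$ fall in at most $C\la^{15}$ time intervals during which $X$ stays in $B(y,5R_b)$. Since $y$ is not crowded, $I'$ meets these in at most $\la^{20}$ intervals. So (P2) at scale $b$ applies.
\end{proof}

\begin{proposition}\label{prp:step}
If $M$ is large enough, then $P(b)$ implies $P(n)$ for all large $b$.
\end{proposition}
\begin{proof}
(P1) follows from the definition, since $\hat A\le b^4$ and $A^\circ\le b^C$ near $x$. (P4) follows from \eqref{eq:sigma}, since $\la^CN^{-1/2}<1/\log b-1/\log n$.

\emph{Proof of (P3).} Take $A'=A$ and $i=g$, so that $R=\ell_n$, and let $\Sigma$ be the spots of $A$. Here failures are negligible, and the occupation hypothesis of Lemma~\ref{lem:occ} holds trivially up to time $\ell_n^2$. So the states of the walk are regular off $\Sigma^{2\la\rho}$.

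To move $\la_n^3\sqrt n$, the walk must pass a point whose distance from $\Sigma$ and from the sphere of that radius is at least $\la^{5/2}\sqrt n$. Its state there is $n$-diffusive. Hence it moves this far within $n$ steps with probability at most $2/n$.

By Lemma~\ref{lem:hit}(b) with $r=\rho'$, the walk hits $y$, before the stopping time in (P3), with probability at most $b^C(1+|x-y|)^{2-d}$. By Lemmas~\ref{lem:occ}(a) and~\ref{lem:aside}(b) it spends time at most $b^C$ there.

Next apply Lemma~\ref{lem:kick} with $H_0=\hat A$, omitting the steps set aside. By Lemma~\ref{lem:aside} there are at most $b^C$ kicks, and $\mathrm I_{j_*}$ applies to every $H_t$. Thus
\[ D_n(A,x;\hat A,x)\le b^Cn^{-1/2}. \]
The same bound holds from a neighbor $x'$ of $x$, also if $\delta_{c(x,x')}$ is added to $A^\circ$ and $x$ is added to the spots. By $\mathrm I_{j_*}$ for $\hat A$ and the triangle inequality,
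\[ \nabla_n(A,x)\le b^Cn^{-1/2},\qquad D_n(A,x;0,x)\le h_{j_*}+b^Cn^{-1/2}. \]
These exponents $C$ depend only on $d$, so for large $M$ we have $b^C\le n^\eta$ and $h_{j_*}\le n^{-3\theta/4}$. This proves (P3).

\emph{Proof of (P2).} We build $\Sigma$, beginning with $X_0$ and the spots of $A$ and $A'$.

Whenever a vertex fails at distance more than $5R_b$ from the failures already listed, add it to the list. Fix $4M$ vertices whose balls $B(y,2R_b)$ are disjoint. For each, consider the supremum, over adversaries outside its ball, of its conditional probability of failure given the path so far. A step from outside the ball cannot increase this number, and a step from inside does not increase its mean. So the product of the $4M$ numbers is a supermartingale, and all these vertices fail with probability at most $(2b^{-\kappa})^{4M}$. By a union bound, fewer than $4M$ failures are listed, except with probability $n^{-\kappa}/4$. Let $\Sigma_s$ be the initial spots together with the failures listed by time $s$.

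We must also keep the index in property (3) from growing. Let $V_k$ be the set of vertices of $B(x,R)$ at which $\hat A$ or $\hat A'$ is not $(b,k)$-good, so that $|V_k|\le2gb^{\alpha_k}$. \emph{Count} $y\in V_k$ if it lies outside $\Sigma_s^{2\la^2\rho}$ at the first time $s$ that $X$ enters $B(y,3R_b)$.

An \emph{epoch} begins when $X$ is in $B(x,2R)$, and ends when $X$ leaves $B(x,3R)$ or a failure is listed. By Lemma~\ref{lem:occ}(b) there are at most $\la^{16}$ epochs up to time $t$. By Lemma~\ref{lem:occ} and $\mathrm{II}_{j_*-1}$, the hypothesis of Lemma~\ref{lem:hit} holds during each of them, with $2\la\rho$ in place of $\rho$. We stop counting if it ever fails. At any time, the expected number of vertices still to be counted in the current epoch is at most
\[ C\sum_{y\in V_k}\min\bigl(1,(R_b/|X_s-y|)^{1/2}\bigr)\le CR_b^{1/2}|V_k|^{1-1/(2d)}. \]
By Khasminskii's bound, at most $b^{\alpha_{k+1}}$ vertices of $V_k$ are counted, outside a rare event.

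When a vertex of $V_{k_*-1}$ is counted, \emph{record} it if it is farther than $\rho_0$ from those recorded before. At the start of an epoch, or just after a recording, the walker is at distance at least $\rho_0/2$ from every vertex that can still be recorded. So a further recording occurs in that epoch with probability at most $Cb^{2d+1}(R_b/\rho_0)^{1/2}\le1/b$. The probability of $2\kappa M$ recordings is at most $(2\la^{16}/b)^{2\kappa M}\le n^{-\kappa}/4$.

Given $t$ and $I$, let $\Sigma$ consist of $\Sigma_t$, the recorded vertices, and a maximal set of crowded vertices whose balls $B(y,5R_b)$ are disjoint. The last set has at most $4M^{40}$ points, so $|\Sigma|\le J_{i+1}$. We decompose
\[ A+X[I]=\bigl(\hat A+X[I']\bigr)+\bigl(A^\circ+X[I\setminus I']\bigr). \]
The environment $X[I\setminus I']$ is a sum of at most $\la^{21}$ differences $A^\circ_s-A^\circ_{s'}$. Since $\sqrt{\En}$ is a seminorm, Lemma~\ref{lem:aside}(b) gives property (1) for $i+1$. Lemma~\ref{lem:aside}(c) gives property (2). It also shows that a vertex can cease to be $(b,k+1)$-good only if it is a counted vertex of $V_k$ outside $\Sigma^{\rho'/2}$. There are at most $b^{\alpha_{k+1}}$ of these, and for $k=k_*-1$ there are none, because every counted vertex is within $\rho_0$ of a recorded one. The bound for index $0$ is trivial. This gives property (3).
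\end{proof}

\section{Transience in $\Z^d$, $d\ge3$}

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is an $\eps>0$ such that every self-repelling walk $X$ on $\Z^d$ with $\eps$-weak site or bond repulsion has the following properties. The expected number of its visits to each vertex is finite, so it is transient. As $n\to\infty$, the process $X_{\lfloor nt\rfloor}/\sqrt n$ converges in law, uniformly on compact time intervals, to $\sigma$ times standard Brownian motion, for a constant $\sigma>0$. In particular this holds for the true self-avoiding walk with $0<\beta\le\eps^2$.
\end{theorem}
\begin{proof}
The lazy walk is the original walk run by an independent clock of asymptotic speed $1/2$, so it is enough to treat the lazy walk. By Lemma~\ref{lem:base} and Proposition~\ref{prp:step}, $P(b)$ holds along a sequence $b=b_0,b_0^M,b_0^{M^2},\dots$. The initial environment is $0$ or $\delta_0$, and at every stage it is regular on all of $\Z^d$. By Lemma~\ref{lem:close} at level $j_*-1$, so are the states of the walk up to time $Nn$, except with negligible probability.

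Let $b/2\le t\le n/2$. For each $s\le t$, Lemma~\ref{lem:green} bounds the expected time at $y$ during $[t,2t]$ by $Q^3\E(1+|X_s-y|)^{-1}$. Average over $s$ and apply Lemma~\ref{lem:green} again. The result is at most $CQ^6/\sqrt t\le t^{-1/3}$, which is summable over dyadic $t$.

Now let $\la^{25}\sqrt b\le r\le N^{1/5}\sqrt n$. As $b$ runs through the sequence, these ranges cover all large $r$. By $\mathrm{II}_{j_*-1}$ and Lemma~\ref{lem:hit}(a), the process $X_{r^2\cdot}/r$ is within $o(1)$ in law of Brownian motion with covariance $\sigma^2(r^2/\la^{10})\mathrm{Id}/d$. The changes in \eqref{eq:sigma} are summable over all levels of all stages, so $\sigma^2(t)$ converges as $t\to\infty$. By (P4) its limit is at least $1/4$.
\end{proof}

The prediction of \cite{APP} is for every $\beta$, and our proof covers only small $\beta$. Weakness was used only in Lemma~\ref{lem:base}, so for stronger repulsion it would suffice to verify $P(n)$ at one large scale, but we have no method for doing so. In $\Z^2$ the walk is expected to be logarithmically superdiffusive, and there the intersections are too frequent for our argument.

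\end{document}
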